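\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{problem}[subsection]{Problem}
\theoremstyle{definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\ms}{\mathscr}
\newcommand{\m}{\boldsymbol{\mu}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fet}{Fet}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}

\title[The fundamental group of a curve]{An algebraic proof of the presentation of the fundamental group of a curve}
\author{Claude}
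\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove by algebraic methods that the prime-to-$p$ fundamental group of a smooth curve over an algebraically closed field of characteristic exponent $p$ has the usual presentation, with ramification elements as generators at the punctures. This solves a problem posed in SGA~1, and removes the hypothesis from the conditional theorems of Lieblich and Olsson. The main step compares two degenerations, over a real closed field, of the projective line minus two pairs of conjugate points. Finite generation in all dimensions follows. An appendix proves the required van Kampen theorem using stacks.
\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ and write $p$ for its characteristic exponent. Let $C/k$ be a connected proper smooth curve of genus $g$, let $P_1,\dots,P_n\in C(k)$ be distinct points ($n\geq 0$), and put $C^\circ=C-\{P_1,\dots,P_n\}$. We write $\pi_1^t$ for the tame fundamental group, and a prime denotes the maximal prime-to-$p$ quotient of a profinite group.

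Grothendieck determined $\pi_1'(C^\circ)$ by transporting the curve to the complex numbers and applying Riemann's existence theorem \cite[X.2.6, XIII.2.12]{SGA1}. In \cite[X.2.7]{SGA1} he raised the question of avoiding this transcendental step. The following form of the question contains Problems 1.1 and 1.2 of \cite{LO}.

\begin{problem}\label{problem}
Let $S_{g,n}$ be the profinite group with generators $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$, $\gamma_1,\dots,\gamma_n$ and the single relation
\begin{equation}\label{relation}
[\alpha_1,\beta_1]\cdots[\alpha_g,\beta_g]\,\gamma_1\cdots\gamma_n=1.
\end{equation}
Prove algebraically that $\pi_1'(C^\circ)\simeq S_{g,n}'$, in such a way that $\gamma_j$ generates an inertia group at $P_j$.
\end{problem}

Several quotients of the fundamental group have been computed algebraically. Wingberg \cite{Wingberg} treated the pro-$\ell$ quotient, and Lieblich and Olsson \cite{LO} deduced the pro-nilpotent case. Borne and Emsalem \cite{BE}, following Serre \cite{Serre}, showed that for $n\geq1$ the pro-solvable quotients of $\pi_1'(C^\circ)$ and $S'_{g,n}$ are abstractly isomorphic. Patching produces quotients which need not be solvable: Pop's ``half'' Riemann existence theorem gives free quotients of about half the expected rank (see \cite{Pop} and \cite{Harbater}). For the whole group, we know of no earlier algebraic proof even of finite generation.

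Lieblich and Olsson also proved conditional results \cite[Theorems 1.3(ii) and 1.4(i)]{LO}. For suitable classes $\ms C$ of finite groups of order prime to $p$, they assume that the pro-$\ms C$ fundamental group of $\P^1-\{0,1,\infty\}$ is free on two ramification elements. They conclude that the pro-$\ms C$ fundamental group of $C^\circ$ is free of rank $2g+n-1$ if $n\geq 1$, and has $2g$ generators and one undetermined relation if $n=0$.

In this paper we prove their hypothesis, determine the relation, and so solve Problem \ref{problem}. As in \cite{LO}, the point of the theorems below is that their proofs are algebraic. Fix a generator $\zeta$ of $\Zh'(1)=\varprojlim_{(N,p)=1}\m_N(k)$. A \emph{ramification element} at $P_j$ is the image of $\zeta$ under a ramification map at $P_j$ (Paragraph \ref{P:ram}).

\begin{thm}\label{T:main}
There is a surjection $S_{g,n}\to\pi_1^t(C^\circ)$ which sends each $\gamma_j$ to a ramification element at $P_j$ and induces an isomorphism $S_{g,n}'\simeq\pi_1'(C^\circ)$. In particular $\pi_1(C^\circ)\simeq S_{g,n}$ if $k$ has characteristic $0$.
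\end{thm}

The essential case is the following.

\begin{thm}\label{T:line}
The group $\pi_1(\P^1_{\Qb}-\{0,1,\infty\})$ contains ramification elements $\delta_0,\delta_1,\delta_\infty$ at $0,1,\infty$ with $\delta_0\delta_1\delta_\infty=1$, and it is the free profinite group on any two of them.
\end{thm}

It turns out that the relation alone characterizes the systems of generators in question.

\begin{thm}\label{T:any}
Suppose that $k$ has characteristic $0$ and that $n\geq1$. Every homomorphism $S_{g,n}\to\pi_1(C^\circ)$ which sends each $\gamma_j$ to a generator of an inertia group at $P_j$ is an isomorphism.
\end{thm}

Finally, we remove the restriction to pro-solvable quotients in \cite[Theorem 1.5]{LO}.

\begin{thm}\label{T:higher}
If $X$ is a connected scheme of finite type over $k$, then $\pi_1'(X)$ is finitely generated. If $X$ is moreover proper, then $\pi_1(X)$ is finitely generated.
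\end{thm}

The proof of Theorem \ref{T:line} uses the curves
$$
W_\lambda=\P^1-\{\pm i,\pm i\lambda\},\qquad 0<\lambda<1,
$$
over a real closed field. Let $Q_\lambda$ be the quotient of the arithmetic fundamental group of $W_\lambda$ by the involutions coming from its real points. An argument with signatures of trace forms shows that $Q_\lambda$ does not depend on $\lambda$. We compute it at the two ends of the interval. At $\lambda=1$ the curve breaks into two conjugate copies of $\P^1-\{0,1,\infty\}$, and $Q_\lambda$ is the full geometric fundamental group of one of them. At $\lambda=0$ it breaks into two real lines, each carrying a pair of conjugate punctures, and $Q_\lambda$ is the free product of two copies of $\Zh$. The relation $\delta_0\delta_1\delta_\infty=1$ is found by following the centralizer of an involution from one end to the other.

\begin{rem}
Here is what the proof of Theorem \ref{T:main} takes for granted. From the theory of the fundamental group we use Grothendieck's existence theorem, Abhyankar's lemma, purity of the branch locus, and the specialization theorem which follows from them. We also use the elementary theory of curves and their Jacobians, Belyi's construction, and two basic facts about profinite groups. From the Artin--Schreier theory of real closed fields we need only what is in \cite[XI]{Lang}. No use is made of the real or complex numbers, of Tarski's transfer principle, or of semialgebraic topology. As in \cite{LO}, positive characteristic is reached by specialization from characteristic $0$.
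\end{rem}

\begin{rem}
Degenerations in which the punctures come together in pairs, as they do at $\lambda=0$, underlie the patching constructions of Harbater and Pop \cite{Harbater,Pop}. The van Kampen theorem for a degenerating curve is well known (see \cite{IN,Saidi}). The fundamental groups of punctured lines over the real numbers were described by Krull and Neukirch \cite{KN}, starting from Riemann's existence theorem. The idea of reaching all curves through open subgroups of $\pi_1(\P^1-\{0,1,\infty\})$, with the Nielsen--Schreier theorem and the Hopfian property, is taken from \cite{LO}. The new step is the comparison of the two degenerations in \S\ref{S:line}.
\end{rem}

\begin{notation}
Homomorphisms of profinite groups are continuous, and subgroups are closed. Generators, free groups, free products and pushouts are understood in the profinite sense. We put $[a,b]=aba^{-1}b^{-1}$. The letter $i$ always denotes a square root of $-1$. The category of finite \'etale covers of $X$ is written $\Fet(X)$. Base points are omitted when they play no role.
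\end{notation}

\section{Ramification maps and specialization}\label{S:prelim}

This section recalls the standard facts we need.

\begin{pg}\label{P:ram}
Let $P$ be one of the points $P_j$ and let $u$ be a uniformizer at $P$. The tame Galois group of $k((u))$ is $\Zh'(1)$, where $\eta=(\eta_N)$ acts by $u^{1/N}\mapsto\eta_Nu^{1/N}$. The morphism $\Spec k((u))\to C^\circ$ therefore gives a conjugacy class of homomorphisms
$$
\rho:\Zh'(1)\to\pi_1^t(C^\circ).
$$
These are the \emph{ramification maps} at $P$, and their images are the \emph{inertia groups} at $P$. In characteristic $0$ we write $\Zh(1)$ for $\Zh'(1)$, and we will use the following properties.
\begin{enumerate}
\item[(a)] The group $\pi_1(C^\circ\cup\{P\})$ is the quotient of $\pi_1(C^\circ)$ by the normal subgroup generated by an inertia group at $P$ \cite[Proposition 3.3]{LO}.
\item[(b)] The roots of a unit $f$ on $C^\circ$ define a Kummer character $\kappa_f:\pi_1(C^\circ)\to\Zh(1)$, and $\kappa_f(\rho(\eta))=\eta^{\ord_Pf}$. If $C^\circ=\mathbb G_m$ and $f$ is the coordinate, then $\kappa_f$ is an isomorphism, by the Riemann--Hurwitz formula.
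\item[(c)] Let $H\subset\pi_1(C^\circ)$ be an open subgroup, $C'\to C$ the associated branched cover, and $\delta$ a ramification element at $P$. The points of $C'$ over $P$ correspond to the orbits of $\delta$ on $H\backslash\pi_1(C^\circ)$. If the orbit of $Hs$ has length $e$, then the corresponding point has ramification index $e$, and $s\delta^es^{-1}$ is a ramification element of $H$ at that point.
\end{enumerate}
\end{pg}

\begin{thm}[Specialization]\label{T:sp}
Let $V$ be a complete discrete valuation ring with residue field $k$ and with fraction field $L$ of characteristic $0$. Let $\ms U$ be the complement of finitely many disjoint sections in a proper smooth $V$-curve with geometrically connected fibers. In the diagram
$$
\pi_1(\ms U_{\overline L})\longrightarrow\pi_1^t(\ms U)\longleftarrow\pi_1^t(\ms U_k)
$$
the right arrow is an isomorphism, and the left arrow is a surjection which induces an isomorphism on prime-to-$p$ quotients. The resulting map $\pi_1(\ms U_{\overline L})\to\pi_1^t(\ms U_k)$ is compatible with the ramification maps along each section, via reduction of roots of unity.
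\end{thm}

An algebraic proof is given in \cite[Theorem A.7, Corollary A.12, Lemma 3.5]{LO}.

\begin{lem}\label{L:inv}
If $k\subset k'$ are algebraically closed fields of characteristic $0$, then $\pi_1(C^\circ_{k'})\to\pi_1(C^\circ)$ is an isomorphism, compatible with the ramification maps.
\end{lem}

\begin{proof}
The compatibility is clear, and connected covers stay connected over $k'$. It remains to descend a connected cover $Y\to C^\circ_{k'}$ to $k$. Let $N$ be a multiple of its ramification indices. Choose $f\in k(C)^\times$ with a simple zero at each $P_j$, and let $C_1$ be the proper smooth curve with function field $k(C)(f^{1/N})$. By Abhyankar's lemma the pullback of $Y$ extends to an \'etale cover of $C_{1,k'}$. This cover is defined over $k$ by the proper case \cite[X.1.8]{SGA1}. Hence $k'(Y)\subset k'L$ for some finite Galois extension $L/k(C)$. Since $\Gal(k'L/k'(C))=\Gal(L/k(C))$, the cover $Y$ is defined over $k$.
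\end{proof}

\begin{pg}\label{P:setup}
We will need the van Kampen theorem for the degeneration $xy=t$, with a base point that is preserved by the symmetries of the node. Let $k$ have characteristic $0$. For $N\geq1$ put
$$
A_N=k[[x_N,y_N]],\qquad t_N=x_Ny_N.
$$
We embed $A_N$ in $A_{NN'}$ by $x_N=x_{NN'}^{N'}$ and $y_N=y_{NN'}^{N'}$, and write $x,y,t$ for $x_1,y_1,t_1$. Put
$$
\Omega=\bigcup_N\Frac A_N,\qquad K=\bigcup_Nk((t_N))\subset\Omega,
$$
$$
\Omega_1=\bigcup_Nk((x_N)),\qquad\Omega_2=\bigcup_Nk((y_N)).
$$
The fields $K$, $\Omega_1$ and $\Omega_2$ are algebraically closed. The group $T=\Zh(1)$ acts on $A_N$, $\Omega$, $\Omega_1$ and $\Omega_2$ by
$$
x_N\mapsto\eta_Nx_N,\qquad y_N\mapsto\eta_N^{-1}y_N.
$$

Let $D_1$ and $D_2$ be finite subsets of $\P^1(k)-\{0\}$. Let $U_1=\P^1_k-(D_1\cup\{0\})$, with coordinate $x$, and $U_2=\P^1_k-(D_2\cup\{0\})$, with coordinate $y$. Let $U$ be the projective $x$-line over $K$ minus the points where $x\in D_1$ or $y=t/x\in D_2$.

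Let $M\subset\Omega$ be the largest algebraic extension of $K(x)$ in $\Omega$ which is unramified over $U$. Define $M_j\subset\Omega_j$ in the same way from $U_j$, so that
$$
\Pi_1=\Gal(M_1/k(x)),\qquad\Pi_2=\Gal(M_2/k(y))
$$
are the fundamental groups of $U_1$ and $U_2$. The action of $T$ gives homomorphisms $\tau_j:T\to\Pi_j$, whose images are inertia groups at $0$.
\end{pg}

\begin{thm}\label{T:vK}
Every finite \'etale cover of $U$ splits over $\Omega$, so that $\Delta=\Gal(M/K(x))$ is the fundamental group of $U$. There are homomorphisms $\iota_j:\Pi_j\to\Delta$ with the following properties.
\begin{enumerate}
\item[(i)] We have $\iota_1\tau_1=\iota_2\tau_2$, and $\iota_1,\iota_2$ make $\Delta$ the pushout of $\Pi_1\leftarrow T\to\Pi_2$.
\item[(ii)] The map $\iota_1$ (resp.\ $\iota_2$) carries an inertia group at $a\in D_1$ (resp.\ $a\in D_2$) onto an inertia group at the point $x=a$ (resp.\ $y=a$).
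\item[(iii)] Let $j\mapsto j'$ be a permutation of $\{1,2\}$, and suppose given an involution of $k$ carrying each $D_j$ to $D_{j'}$. Let $c$ act on the rings $A_N$ by this involution on the coefficients, fixing $x_N$ and $y_N$ if $j'=j$ and exchanging them otherwise. Then the induced maps $c:\Omega\to\Omega$ and $c:\Omega_j\to\Omega_{j'}$ carry $M$ to $M$ and $M_j$ to $M_{j'}$, and
$$
c\,\iota_j(\gamma)\,c^{-1}=\iota_{j'}(c\gamma c^{-1})\qquad(\gamma\in\Pi_j).
$$
\end{enumerate}
\end{thm}

The proof is in the appendix. It requires no information about the groups $\Pi_j$.

\section{Real involutions}\label{S:real}

\begin{pg}\label{P:real}
Let $E$ be a real closed field and let $B$ be a dense open subscheme of the projective $z$-line over $E$. If $E'\supset E$ is real closed, its absolute Galois group has order $2$. A point $e\in B(E')$ therefore defines a conjugacy class $[e]$ of involutions in the arithmetic fundamental group $\pi_1(B)$. They act nontrivially on $E(i)$. If $Y\to B$ is finite \'etale, the number of fixed points of an element of $[e]$ on a geometric fiber of $Y$ is the number of $E'$-points of $Y_e$.

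These classes will often arise as follows. Let $\Omega'\supset E(z)$ be a field over which every finite \'etale cover of $B$ splits. Let $c$ be an automorphism of order $2$ of $\Omega'$ over $E(z)$ whose fixed field is formally real. Then $\Omega'={\Omega'}^{c}(i)$ embeds in $E'(i)$, where $E'$ is a real closure of ${\Omega'}^c$, and $c$ is induced by the conjugation of $E'(i)$. So the element of $\pi_1(B)$ defined by $c$ lies in the class $[z]$ of the point $z\in B(E')$.
\end{pg}

The next lemma is a form of the classical method of Hermite and Sylvester for counting real roots.

\begin{lem}\label{L:sturm}
Let $a<b$ be elements of $E\cup\{\pm\infty\}$, and suppose that every element of $E$ strictly between $a$ and $b$ is a point of $B$. Then the class $[e]$ is the same for all real closed fields $E'\supset E$ and all $e\in E'$ with $a<e<b$.
\end{lem}

\begin{proof}
Such an $e$ either lies in $E$ or is transcendental over $E$, so it is a point of $B$. Let $Y\to B$ be finite \'etale. The fiber $Y_e$ is the spectrum of a product of copies of $E'$ and $E'(i)$, whose trace forms are $\langle1\rangle$ and $\langle2,-2\rangle$. Thus the number of $E'$-points of $Y_e$ is the signature $\sigma(e)$ of its trace form.

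We claim that $\sigma(e)$ is constant. The trace form of $Y/B$ is nondegenerate, so $B$ is covered by dense open subschemes $B_1,\dots,B_r$ on each of which the form is diagonal with unit entries. Call an open interval with endpoints in $E\cup\{\pm\infty\}$ \emph{good} if its $E$-points all lie in a single $B_l$. A unit on $B_l$ is a product of a constant, of powers of linear polynomials with no zero in $B_l$, and of powers of polynomials $(z-v)^2+w^2$ with $v\in E$ and $w\in E^\times$. On such an interval its sign is therefore independent of $E'$ and $e$. Hence $\sigma$ is constant on each good interval. The finitely many $E$-points outside $B_1$ cut $(a,b)$ into good intervals. Each of these points lies in a good interval, which meets the two adjacent pieces. This proves the claim.

Now let $c_1\in[e_1]$ and $c_2\in[e_2]$ for two points as in the statement. By the claim, $c_1$ and $c_2$ have the same number of fixed points on every finite $\pi_1(B)$-set. Let $G$ be a finite quotient of $\pi_1(B)$ through which the action on $E(i)$ factors. Since $c_1$ has a fixed point on $G/\langle c_1\rangle$, so does $c_2$. As both have order $2$ in $G$, they are conjugate in $G$. By compactness they are conjugate in $\pi_1(B)$.
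\end{proof}

\section{The punctured line: proof of Theorem \ref{T:line}}\label{S:line}

\begin{pg}\label{P:Q}
In this section $R$ is a real closure of $\Q$ and $k=R(i)=\Qb$. Conjugation of $k$ over $R$ inverts every root of unity $\omega$, because $\omega\bar\omega$ is a positive root of unity in $R$. In the notation of Paragraph \ref{P:setup}, let
$$
E=\bigcup_NR((t_N)).
$$
This field is formally real and $E(i)=K$, so it is real closed. We have $0<t_N<1$, since $t_N$ and $1-t_N$ are nonzero squares.

For $\lambda\in E-R$ with $0<\lambda<1$, put
$$
W_\lambda=\P^1_E-\{(z^2+1)(z^2+\lambda^2)=0\},\qquad\Gamma_\lambda=\pi_1(W_\lambda).
$$
No $E$-point has been removed, so by Lemma \ref{L:sturm} we have $[e]=[0]$ for every element $e$ of every real closed extension of $E$. Choose $c\in[0]$, and let $Q_\lambda$ be the quotient of $\Gamma_\lambda$ by the normal subgroup generated by $c$. We consider three subgroups of $Q_\lambda$, each well defined up to conjugacy:
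\begin{enumerate}
\item the image $I_\lambda$ of an inertia group at $z=\pm i$;
\item the image $J_\lambda$ of an inertia group at $z=\pm i\lambda$;
\item the image $Z_\lambda$ of the centralizer of $c$ in $\Gamma_\lambda$.
\end{enumerate}
The signs do not matter, because inertia groups at conjugate points are conjugate in $\Gamma_\lambda$.
\end{pg}

\begin{prop}\label{P:const}
For any two such values $\lambda$ and $\lambda'$ there is an isomorphism $Q_\lambda\simeq Q_{\lambda'}$ carrying $I_\lambda,J_\lambda,Z_\lambda$ to conjugates of $I_{\lambda'},J_{\lambda'},Z_{\lambda'}$ respectively.
\end{prop}

\begin{proof}
Let $B$ be the affine $\Lambda$-line over $R$ minus $\{0,\pm1\}$, let $F=R(\Lambda)$, and let $G_F=\Gal(\overline F/F)$. Put
$$
\ms W=\P^1_B-\{(z^2+1)(z^2+\Lambda^2)=0\}.
$$
The divisor removed is finite \'etale over $B$. We take all base points on the section $z=0$. This section gives a decomposition $\pi_1(\ms W_F)=\Delta_0\rtimes G_F$, where $\Delta_0=\pi_1(\ms W_{\overline F})$.

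The action of $G_F$ on $\Delta_0$ factors through $\pi_1(B)$. To see this, let $b\in B(k)$, $V=k[[\Lambda-b]]$ and $L=\Frac V$. The kernel of $G_F\to\pi_1(B)$ is generated by the images of the groups $\Gal(\overline L/L)$, for all $b$ and all $F$-embeddings $\overline F\subset\overline L$. It is therefore enough to show that these groups act trivially. By Lemma \ref{L:inv} we have $\pi_1(\ms W_L)=\Delta_0\rtimes\Gal(\overline L/L)$. The map from this group to $\pi_1(\ms W_V)$ is injective on $\Delta_0$, by Theorem \ref{T:sp} in residue characteristic $0$. On $\Gal(\overline L/L)$ it factors through $\pi_1(\Spec V)=1$. Hence the two factors commute, as required.

Since $\lambda$ is transcendental over $R$, it defines an embedding $F\subset E$, which we extend to $\overline F\subset K$. The conjugation of $K$ over $E$ restricts to an involution $c_\lambda\in G_F$. By Lemma \ref{L:inv},
$$
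\Gamma_\lambda=\Delta_0\rtimes\langle c_\lambda\rangle,
$$
and $c_\lambda$ belongs to the class $[0]$ of $\Gamma_\lambda$. On the other hand, the image of $c_\lambda$ in $\pi_1(B)$ belongs to the class $[\lambda]$ of the point $\lambda\in B(E)$.

Apply Lemma \ref{L:sturm} to $B$ and the interval $(0,1)$. We obtain $h\in G_F$ such that $hc_\lambda h^{-1}$ and $c_{\lambda'}$ have the same image in $\pi_1(B)$, and hence the same action on $\Delta_0$. The formulas $\delta\mapsto h\delta h^{-1}$ for $\delta\in\Delta_0$ and $c_\lambda\mapsto c_{\lambda'}$ then define an isomorphism $\Gamma_\lambda\simeq\Gamma_{\lambda'}$. Each of the sets $\{\pm i\}$ and $\{\pm i\Lambda\}$ is stable under $h$, so this isomorphism preserves both families of inertia groups. The proposition follows.
\end{proof}

We first compute at the end $\lambda=1$. Put $\Pi=\pi_1(\P^1_k-\{0,1,\infty\})$.

\begin{prop}\label{P:one}
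Let $s=t_2$ and $\lambda=(1-s)/(1+s)$. There is an isomorphism $Q_\lambda\simeq\Pi$ carrying $Z_\lambda$, $J_\lambda$, $I_\lambda$ to inertia groups at $0$, $1$, $\infty$ respectively.
\end{prop}

\begin{proof}
Take $D_1=D_2=\{1,\infty\}$ in Paragraph \ref{P:setup}, so that $\Pi_1=\Pi$. Let $c$ act on $A_N$ by conjugating the coefficients and exchanging $x_N$ and $y_N$. Its ring of invariants is the ring of power series over $R$ in $x_N+y_N$ and $i(x_N-y_N)$. Hence $\Omega^c$ is formally real. Also $K^c=E$.

Since $xy=s^2$, the function
$$
z=i\,\frac{s-x}{s+x}=-i\,\frac{s-y}{s+y}
$$
is fixed by $c$, and so $K(x)^c=E(z)$. The four punctures
$$
x=\infty,\qquad y=\infty,\qquad x=1,\qquad y=1
$$
of $U$ are the points $z=-i$, $z=i$, $z=-i\lambda$, $z=i\lambda$. Thus $U=W_{\lambda,K}$ and
$$
\Gamma_\lambda=\Gal(M/E(z))=\Delta\rtimes\langle c\rangle.
$$
By Paragraph \ref{P:real} we have $c\in[z]=[0]$.

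The isomorphism $c:\Omega_1\to\Omega_2$ is $T$-equivariant, because $c(\eta_Nx_N)=\eta_N^{-1}y_N$. So the induced isomorphism $\theta:\Pi_1\to\Pi_2$ satisfies $\theta\tau_1=\tau_2$. By Theorem \ref{T:vK}(i) and (iii), a homomorphism from $\Gamma_\lambda$ to a finite group $G$ is the same as a triple $(\phi_1,\phi_2,\epsilon)$, with $\phi_j:\Pi_j\to G$ and $\epsilon\in G$, such that
$$
\epsilon^2=1,\qquad\phi_2\theta=\epsilon\phi_1\epsilon^{-1},\qquad\phi_1\tau_1=\phi_2\tau_2.
$$
Here $\epsilon$ is the image of $c$. Eliminating $\phi_2$, we get the following description.
\begin{enumerate}
\item[$(*)$] Homomorphisms $\Gamma_\lambda\to G$ correspond to pairs $(\phi_1,\epsilon)$ such that $\epsilon^2=1$ and $\epsilon$ centralizes $\phi_1\tau_1(T)$.
\end{enumerate}
Taking $\epsilon=1$ shows that $\iota_1$ induces an isomorphism $\Pi_1\simeq Q_\lambda$. The assertions about $I_\lambda$ and $J_\lambda$ follow from Theorem \ref{T:vK}(ii).

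It remains to show that $Z_\lambda$ corresponds to $\tau_1(T)$. It contains $\tau_1(T)$ by $(*)$. Conversely, let $\phi:\Pi_1\to G$ be a finite quotient and let $H=\phi\tau_1(T)$. Let $\epsilon$ be the basis vector of the permutation module $\mathbb F_2[G/H]$ given by the coset $H$. By $(*)$, the pair $(\phi,\epsilon)$ defines a homomorphism
$$
\Gamma_\lambda\to\mathbb F_2[G/H]\rtimes G,
$$
whose projection to $G$ is the composite $\Gamma_\lambda\to Q_\lambda\simeq\Pi_1\to G$. An element $(v,h)$ of the semidirect product commutes with $\epsilon$ only if $h\in H$. Hence $\phi(Z_\lambda)\subset H$. As $\phi$ is arbitrary, $Z_\lambda=\tau_1(T)$.
\end{proof}

\begin{pg}\label{P:split}
We turn to the end $\lambda=0$. Now take $D_1=D_2=\{\pm i\}$, and let $c$ act on $A_N$ by conjugating the coefficients and fixing $x_N$ and $y_N$. Let $c_j$ be the induced involution of $\Omega_j$. The curve $U_j$ is defined over $R$, and
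$$
\Gamma^{(j)}=\Pi_j\rtimes\langle c_j\rangle
$$
is the fundamental group of its model over $R$. Let $Q^{(j)}$ be the quotient of $\Gamma^{(j)}$ by the normal subgroup generated by $c_j$.
\end{pg}

\begin{lem}\label{L:comp}
For $j=1,2$ the following hold.
\begin{enumerate}
\item[(i)] There is $u_j\in\Gamma^{(j)}$ with $u_jc_ju_j^{-1}=\tau_j(\zeta)c_j$. In particular $\tau_j(T)$ has trivial image in $Q^{(j)}$.
\item[(ii)] We have $Q^{(j)}\simeq\Zh$, and the inertia groups at $\pm i$ map onto $Q^{(j)}$.
\item[(iii)] The image of $u_j$ generates $Q^{(j)}$.
\end{enumerate}
\end{lem}

\begin{proof}
We treat $j=1$. For $j=2$, replace $x$ by $y$ and $\zeta$ by $\zeta^{-1}$.

(i) The automorphisms $c_1$ and $\tau_1(\zeta)c_1$ of $\Omega_1$ both act on $k$ by conjugation. The first fixes $x_N$, and the second fixes $\zeta_{2N}x_N$. So they are involutions, with the formally real fixed fields $\bigcup R((x_N))$ and $\bigcup R((\zeta_{2N}x_N))$. In the coordinate $1/x$, the only $R$-point missing from $U_1$ is $\infty$. By Paragraph \ref{P:real} and Lemma \ref{L:sturm}, applied to the interval $(-\infty,\infty)$, the two involutions are conjugate in $\Gamma^{(1)}$.

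(ii) Let $w_N\in1+xk[[x]]$ be the $N$-th root of $w=(1+ix)/(1-ix)$, and let $L=\bigcup k(w_N)$. By \ref{P:ram}(a) and (b), the quotient of $\Gamma^{(1)}$ by the normal subgroup generated by $\tau_1(T)$ is $\Gal(L/R(x))$. The involution $c_1$ inverts both $w_N$ and the roots of unity, so it commutes with $\Gal(L/k(x))$. Thus
$$
\Gal(L/R(x))=\Gal(L/k(x))\times\langle c_1\rangle,
$$
and by (i) we get $Q^{(1)}=\Gal(L/k(x))\simeq\Zh$. The extension $L/k(x)$ is totally ramified at $\pm i$.

(iii) Suppose not. Then for some prime $\ell$ the element $u_1$ lies in the kernel $\Gamma'$ of $\Gamma^{(1)}\to Q^{(1)}/\ell Q^{(1)}$. Since $c_1\in\Gamma'$, it follows that $\tau_1(\zeta)=[u_1,c_1]$ is a commutator in $\Gamma'$. We will contradict this by constructing a character of $\Gamma'$.

The group $\Gamma'$ fixes the field $R(\xi)$, where
$$
\xi=i\,\frac{1-w_\ell}{1+w_\ell}.
$$
Let $\omega$ be a primitive $\ell$-th root of unity. Since $\bar\omega=\omega^{-1}$, the two points $w_\ell=1$ and $w_\ell=\omega$ are $R$-points of the projective $\xi$-line. Choose $f\in R(\xi)$ with a simple zero at the first, a simple pole at the second, and no other zero or pole. Both points lie over $x=0$, so $k(w_\ell,\sqrt f)$ is unramified over $U_1$ and $\sqrt f\in M_1$. Hence $\gamma\mapsto\gamma(\sqrt f)/\sqrt f$ is a homomorphism $\Gamma'\to\{\pm1\}$. As $f$ is a uniformizer of $k[[x]]$, its value on $\tau_1(\zeta)$ is $\zeta_2=-1$. This is the desired contradiction.
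\end{proof}

\begin{prop}\label{P:zero}
Let $\lambda=t$. Then $Q_\lambda$ is the free profinite group on two elements $a$ and $b$ such that, for suitable representatives of the three conjugacy classes of subgroups, $a$ generates $I_\lambda$, $b$ generates $J_\lambda$, and $ba\in Z_\lambda$.
\end{prop}

\begin{proof}
Keep the notation of Paragraph \ref{P:split} and put $z=x$. The punctures of $U$ are $z=\pm i$ and $z=\pm it$, and $\Omega^c=\bigcup\Frac R[[x_N,y_N]]$ is formally real. As before, $\Gamma_\lambda=\Delta\rtimes\langle c\rangle$ with $c\in[0]$. By Theorem \ref{T:vK}(iii), $\iota_j$ extends to a homomorphism $\Gamma^{(j)}\to\Gamma_\lambda$ sending $c_j$ to $c$.

A homomorphism from $Q_\lambda$ to a finite group $G$ is a homomorphism $\Delta\to G$ invariant under conjugation by $c$. By Theorem \ref{T:vK}(i), this is a pair of homomorphisms $Q^{(j)}\to G$ which agree on $T$. The last condition is empty by Lemma \ref{L:comp}(i). So $Q_\lambda$ is the free product of $Q^{(1)}$ and $Q^{(2)}$. By Lemma \ref{L:comp}(ii) and Theorem \ref{T:vK}(ii), these factors are copies of $\Zh$ and represent $I_\lambda$ and $J_\lambda$.

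Let $a$ and $b$ be the images of $u_1$ and $u_2^{-1}$. They are free generators of $Q_\lambda$ by Lemma \ref{L:comp}(iii). Since $\iota_1\tau_1=\iota_2\tau_2$, the elements $\iota_1(u_1)$ and $\iota_2(u_2)$ conjugate $c$ to the same element of $\Gamma_\lambda$. Therefore $\iota_2(u_2)^{-1}\iota_1(u_1)$ centralizes $c$, and its image $ba$ lies in $Z_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:line}]
Combine Propositions \ref{P:const}, \ref{P:one} and \ref{P:zero}. They show that $\Pi$ is free on two elements $a$ and $b$, which generate inertia groups at $\infty$ and at $1$, and that $ba$ lies in an inertia group at $0$. Put
$$
\delta_0=(ba)^{-1},\qquad\delta_1=b,\qquad\delta_\infty=a.
$$
Write $\delta_j=\rho_j(\eta^{(j)})$, where $\rho_j$ is a ramification map at $j$. Applying the Kummer characters of $x$ and $x-1$ to $\delta_0\delta_1\delta_\infty=1$ shows that the three elements $\eta^{(j)}$ have a common value $\eta$. By \ref{P:ram}(b) the map $\rho_\infty$ is injective, so $\eta$ generates $\Zh(1)$.

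The cyclotomic polynomials are irreducible over $\Q$, so some element of $\pi_1(\P^1_\Q-\{0,1,\infty\})$ acts on the roots of unity by taking $\eta$ to $\zeta$. Conjugation by this element is an automorphism of $\Pi$ which takes each $\delta_j$ to the image of $\zeta$ under a ramification map at $j$.
\end{proof}

\section{Higher genus curves}\label{S:genus}

We first show that elements satisfying the relation always generate.

\begin{lem}\label{L:gen}
Every homomorphism $S_{g,n}\to\pi_1(C^\circ)$ as in Theorem \ref{T:any} is surjective.
\end{lem}

\begin{proof}
Otherwise its image lies in a proper open subgroup $H$, corresponding to a connected branched cover $C'\to C$ of degree greater than $1$. The inertia group generated by the image of $\gamma_j$ is contained in $H$. It is therefore an inertia group of $H$ at a point $P_j'$ over $P_j$ at which $C'\to C$ is unramified. In particular there is a second point $P''$ over $P_1$.

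The group $\operatorname{Pic}^0(C')$ is divisible, so there is $f\in k(C')^\times$ whose divisor is congruent to $P_1'-P''$ modulo $2$. The extension obtained by adjoining $\sqrt f$ is ramified exactly at $P_1'$ and $P''$. It defines a character $H\to\{\pm1\}$ which takes the value $-1$ on $\gamma_1$ and the value $1$ on the other $\gamma_j$. This contradicts (\ref{relation}).
\end{proof}

To produce the relation we use the classical Reidemeister--Schreier rewriting and the reduction of quadratic words (compare \cite{HKS}). Thanks to Lemma \ref{L:gen}, only a weak form is needed.

\begin{lem}\label{L:word}
Let $w$ be a word in $r$ letters, each of which occurs once with exponent $1$ and once with exponent $-1$. Then every value of $w$ in a group is a product of $\lfloor r/2\rfloor$ commutators.
\end{lem}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Choose a letter whose two occurrences are as close together as possible. If they are adjacent, cancel them. If not, any letter between them has its other occurrence outside them. After renaming and inverting letters we then have
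\begin{align*}
w&=w_0\,e\,w_1\,f\,w_2\,e^{-1}w_3\,f^{-1}w_4\\
&=w_0w_3\,[w_3^{-1}ew_2^{-1},\,w_2w_1f]\,w_2w_1w_4.
\end{align*}
This is the product of a commutator and the word $w_0w_3w_2w_1w_4$, which is of the same kind in $r-2$ letters.
\end{proof}

\begin{prop}\label{P:belyi}
Let $k=\Qb$, and let $f:C\to\P^1$ be a finite morphism which is \'etale over $\P^1-\{0,1,\infty\}$. Then Theorem \ref{T:main} holds when $P_1,\dots,P_n$ are all the points of $f^{-1}\{0,1,\infty\}$, in any order.
\end{prop}

\begin{proof}
Let $d$ be the degree of $f$. The Riemann--Hurwitz formula gives $2g=d+2-n$. The group $H=\pi_1(C^\circ)$ has index $d$ in $\Pi$. By Theorem \ref{T:line} and the profinite Nielsen--Schreier theorem \cite[3.6.2]{RZ}, it is free of rank $d+1=2g+n-1$. So is $S_{g,n}$. A surjective endomorphism of a finitely generated profinite group is bijective \cite[2.5.2]{RZ}. By Lemma \ref{L:gen}, it is therefore enough to find elements of $H$ satisfying (\ref{relation}), with $\gamma_j$ a ramification element at $P_j$.

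Let $\delta_0,\delta_1,\delta_\infty$ be as in Theorem \ref{T:line}. Let $\ms G$ be the graph with vertex set $H\backslash\Pi$ and with an edge $(v,j)$ from $v$ to $v\delta_j$ for each vertex $v$ and each $j\in\{0,1,\infty\}$. It is connected and has $3d$ edges. We call \emph{faces} the following closed paths:
\begin{enumerate}
\item the $d$ \emph{triangles} $(v,0)(v\delta_0,1)(v\delta_0\delta_1,\infty)$;
\item the $n$ \emph{cycles} traced by the orbits of the $\delta_j$ (see \ref{P:ram}(c)).
\end{enumerate}
Each edge occurs once in exactly one triangle, and once in exactly one cycle. Let $\ms G^*$ be the graph whose vertices are the faces, and in which each edge of $\ms G$ joins the two faces containing it.

The graph $\ms G^*$ is connected. Indeed, the cycles show that $(v,j)$ and $(v\delta_j,j)$ lie in the same component. The triangles then show that $(v,0)$, $(v,1)$ and $(v,\infty)$ lie in the same component for every $v$. Finally, the $\delta_j$ generate a transitive group of permutations of the vertices.

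Choose a spanning tree $\ms T^*$ of $\ms G^*$; it has $d+n-1$ edges. We claim that $\ms G$ stays connected when these edges are removed. Choose a root of $\ms T^*$. An edge $e$ of $\ms T^*$ joins some face to its parent, and the other edges of that face either lie outside $\ms T^*$ or join the face to its children. These other edges form a path in $\ms G$ between the endpoints of $e$. By induction from the leaves, the endpoints of $e$ are joined by a path avoiding $\ms T^*$, which proves the claim. So $\ms G$ has a spanning tree $\ms T$ with no edge in $\ms T^*$.

Choose coset representatives $s_v\in v$ such that $s_v\delta_j=s_{v\delta_j}$ for $(v,j)\in\ms T$. For each edge $e=(v,j)$ put
$$
h_e=s_v\delta_js_{v\delta_j}^{-1}\in H.
$$
The product of the $h_e$ along a triangle is $1$. By \ref{P:ram}(c), the product along the cycle corresponding to $P_l$ is a ramification element $\gamma_l$ at $P_l$. We thus have $d+n$ words with value $1$: the word of each triangle, and for each $l$ the word consisting of $\gamma_l$ followed by the inverse of the word of its cycle. In this system each $\gamma_l$ occurs once, and each letter $h_e$ occurs once with each of the exponents $\pm1$.

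Go through the edges $e$ of $\ms T^*$ one at a time. Since $\ms T^*$ is a tree, at each step the two occurrences of $h_e$ are in different words. Permute these cyclically into the forms $w_1h_e$ and $h_e^{-1}w_2$, and replace them by $w_1w_2$. We end with a single word with value $1$. Delete from it the letters $h_e$ with $e\in\ms T$, whose value is $1$. The number of letters $h_e$ that remain is
$$
3d-(d+n-1)-(d-1)=2g.
$$
Now move the $\gamma_l$ to the right end of the word and put them in order. This replaces them by conjugates in $H$, which are again ramification elements. What stands to their left is a product of $g$ commutators by Lemma \ref{L:word}, and we have obtained (\ref{relation}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Suppose first that $k=\Qb$. Belyi's construction \cite{Belyi}, which consists in composing a given map to $\P^1$ with explicit polynomials, gives a finite morphism $f:C\to\P^1$ that is \'etale over $\P^1-\{0,1,\infty\}$ and sends every $P_j$ into $\{0,1,\infty\}$. Number the points of $f^{-1}\{0,1,\infty\}$ as $P_1,\dots,P_m$, with $m\geq n$. Proposition \ref{P:belyi} identifies the fundamental group of their complement with $S_{g,m}$. By \ref{P:ram}(a), $\pi_1(C^\circ)$ is obtained by setting $\gamma_{n+1}=\dots=\gamma_m=1$, which gives $S_{g,n}$.

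Next let $k$ be arbitrary of characteristic $0$. By Lemma \ref{L:inv} we may assume that $k$ has finite transcendence degree over $\Q$, and we use induction on this degree. Let $k_0\subset k$ be an algebraically closed subfield over which $k$ has transcendence degree $1$. The pointed curve is the geometric generic fiber of a proper smooth pointed curve over some smooth $k_0$-curve. Complete the base at a closed point. Theorem \ref{T:sp} and Lemma \ref{L:inv} identify $\pi_1(C^\circ)$, together with its ramification maps, with the fundamental group of the closed fiber. The inductive hypothesis applies to that fiber.

Finally let $p>1$. The curve $C$ lifts to a proper smooth curve over the ring of Witt vectors of $k$ \cite[III.7.4]{SGA1}, and the $P_j$ lift to disjoint sections by smoothness. The generator $\zeta$ lifts to a generator of $\Zh(1)$. The result follows from Theorem \ref{T:sp} and the case of characteristic $0$.
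\end{proof}

\begin{proof}[Proof of Theorem \ref{T:any}]
The homomorphism is surjective by Lemma \ref{L:gen}, and its target is isomorphic to its source by Theorem \ref{T:main}. It is therefore bijective by \cite[2.5.2]{RZ}.
\end{proof}

\begin{rem}
One can now reverse the usual order of deduction. Take $C=\P^1_{\mathbb C}$ and $n\geq1$. The standard loops around the $P_j$ have product $1$. They map to generators of inertia groups, because a branched cover has the form $z\mapsto z^e$ in local coordinates. By Theorem \ref{T:any}, the profinite completion of the topological fundamental group maps isomorphically to $\pi_1(C^\circ)$. This is Riemann's existence theorem for branched covers of the sphere.
\end{rem}

\section{Deduction of Theorem \ref{T:higher} from Theorem \ref{T:main}}\label{S:higher}

The reduction to curves is standard; compare \cite[\S9]{LO} and \cite[\S3]{ESS}. We recall it to make plain that it is algebraic.

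\begin{pg}
Let $X'\to X$ be either the disjoint union of the members of a finite open covering, or a proper surjection. In both cases it is a morphism of effective descent for finite \'etale covers (for the second, see \cite[IX.4.12]{SGA1}). By \cite[IX.5.1]{SGA1}, the group $\pi_1(X)$ is then generated by finitely many elements together with the images of the fundamental groups of the connected components of $X'$.

Using the first case we may assume that $X$ is separated. Now apply the second case to alterations \cite[4.1]{dJ} of the reduced irreducible components of $X$. We are reduced to proving that $\pi_1^t(X)$ is finitely generated when $X=\overline X-D$, with $\overline X$ smooth, projective and connected and $D$ a strict normal crossings divisor. This gives both assertions, because $D$ is empty if the original scheme is proper.
\end{pg}

\begin{pg}
We use induction on the dimension, the case of curves being Theorem \ref{T:main}. If $\dim X\geq2$, Bertini's theorem gives a smooth connected very ample divisor $Y\subset\overline X$ transverse to all the strata of $D$. Let $\overline Z$ be the normalization of $\overline X$ in a connected tame cover of $X$. The preimage of $Y$ in $\overline Z$ is connected, being an ample divisor on a normal projective variety of dimension at least $2$.

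This preimage is also normal. Indeed, by Abhyankar's lemma $\overline Z$ is \'etale locally a disjoint union of quotients, by groups of order prime to $p$, of Kummer covers branched along $D$. The formation of these quotients commutes with restriction to $Y$, and the restricted Kummer covers are regular by transversality. So the preimage of $Y$ is irreducible, and the cover stays connected over $Y\cap X$. Thus $\pi_1^t(Y\cap X)\to\pi_1^t(X)$ is surjective, which completes the proof of Theorem \ref{T:higher}. \qed
\end{pg}

\appendix

\section{A stacky proof of the van Kampen theorem}

We prove Theorem \ref{T:vK}, keeping the notation of Paragraph \ref{P:setup}. The method is that of the appendix to \cite{LO}, applied to the twisted nodal curves of \cite{ACV}.

\begin{pg}
Put $V_N=k[[t_N]]$, and let $X_N\subset\P^1_{V_N}\times_{V_N}\P^1_{V_N}$ be the closure of the affine curve $xy=t$. Its closed fiber consists of two lines meeting at the node $x=y=0$, and it is smooth over $V_N$ away from the node. The affine curve is the quotient of the regular scheme
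$$
X_N'=\Spec V_N[x_N,y_N]/(x_Ny_N-t_N)
$$
by $\m_N$, acting as in Paragraph \ref{P:setup}. The action is free away from the origin.

Replace the affine part of $X_N$ by the stack $[X_N'/\m_N]$, which changes $X_N$ only at the node. Then apply the $N$-th root construction \cite[A.6]{LO} along the sections $x=a$ for $a\in D_1$ and $y=a$ for $a\in D_2$. These sections are disjoint and avoid the node. The result is a regular Deligne--Mumford stack $\ms X_N$, proper and flat over $V_N$.

The closed fiber of $\ms X_N$ is the union of two smooth stacks $\ms P_{1,N}$ and $\ms P_{2,N}$ meeting transversally in $B\m_N$. Here $\ms P_{j,N}$ is the $N$-th root stack of $\P^1_k$ along $D_j\cup\{0\}$. The complement in $\ms X_N$ of the closed fiber and of the sections is the evident model $U^{(N)}$ of $U$ over $k((t_N))$. There are natural maps $\ms X_{NN'}\to\ms X_N$, and they have ramification index $N'$ along every divisor outside $U^{(N)}$. For the two vertical divisors this holds because $t_N$ is a uniformizer at their generic points.
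\end{pg}

\begin{lem}\label{L:limit}
Restriction gives equivalences
$$
\varinjlim_N\Fet(\ms X_N)\simeq\Fet(U),\qquad\varinjlim_N\Fet(\ms P_{j,N})\simeq\Fet(U_j).
$$
\end{lem}

\begin{proof}
We have $\Fet(U)=\varinjlim\Fet(U^{(N)})$. The first functor is fully faithful because $U^{(N)}$ is a dense open substack of the normal stack $\ms X_N$. Given a finite \'etale cover of $U^{(N)}$, let $N'$ be a multiple of its ramification indices along all the divisors of $\ms X_N$ outside $U^{(N)}$. The residue characteristics are $0$. By Abhyankar's lemma, the normalization of $\ms X_{NN'}$ in the pullback of the cover is therefore \'etale in codimension $1$. It is \'etale by purity \cite[X.3.1]{SGA1}, applied on \'etale charts. The same argument works for $\ms P_{j,N}$.
\end{proof}

\begin{lem}\label{L:glue}
Restriction gives an equivalence
$$
\Fet(\ms X_N)\simeq\Fet(\ms P_{1,N})\times_{\Fet(B\m_N)}\Fet(\ms P_{2,N}).
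$$
\end{lem}

\begin{proof}
Finite \'etale covers extend uniquely over nilpotent thickenings. By the Grothendieck existence theorem for proper stacks \cite[1.4]{Olsson}, restriction from $\ms X_N$ to its closed fiber is therefore an equivalence. The structure sheaf of the closed fiber is the fiber product of those of $\ms P_{1,N}$ and $\ms P_{2,N}$ over that of $B\m_N$. So a finite locally free algebra on it is a pair of such algebras on the components with an isomorphism over $B\m_N$. It is \'etale if and only if both restrictions are, since \'etaleness can be tested on fibers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:vK}]
The complete local ring of $X_N'$ at the origin is $A_N$, so we have a morphism $\Spec A_N\to\ms X_N$. A finite \'etale cover $\ms Y\to\ms X_N$ splits over $A_N$, because this ring is strictly henselian. With Lemma \ref{L:limit}, this proves the first assertion. It also shows that the ring homomorphisms from $A_N$ to $\Omega$, to $\Omega_1$ (killing $y_N$), to $\Omega_2$ (killing $x_N$) and to $k$ induce bijections
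\begin{equation}\label{fibers}
\ms Y(A_N)\simeq\ms Y(\Omega),\qquad\ms Y(A_N)\simeq\ms Y(\Omega_j),\qquad\ms Y(A_N)\simeq\ms Y(k).
\end{equation}
These are $T$-equivariant and compatible with change of $N$. The $\m_N$-set $\ms Y(k)$ is the restriction of $\ms Y$ to $B\m_N$.

(i) Pass to the limit in Lemma \ref{L:glue}, using Lemma \ref{L:limit} and (\ref{fibers}). We find that $Y\mapsto Y(\Omega)$ is an equivalence from $\Fet(U)$ to the category of finite sets with actions of $\Pi_1$ and $\Pi_2$ that agree on $T$. The automorphism group of this fiber functor is $\Delta$. This defines the $\iota_j$ and identifies $\Delta$ with the pushout.

(ii) Let $u$ be a local equation of one of the sections. Consider the morphism
$$
[\Spec V_N[[u^{1/N}]]/\m_N]\to\ms X_N,
$$
whose source has fundamental group $\m_N$. The maps $\Spec K((u))\to U\to\ms X_N$ and $\Spec k((u))\to U_j\to\ms X_N$ both factor through it, and both induce surjections onto $\m_N$. So the two inertia groups in question have conjugate images in $\pi_1(\ms X_N)$ for every $N$. By Lemma \ref{L:limit} we have $\Delta=\varprojlim\pi_1(\ms X_N)$, and the assertion follows by compactness.

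(iii) The automorphism $c$ preserves $K(x)$ and the set of punctures of $U$, and it carries $U_j$ to $U_{j'}$. This gives the assertions about $M$ and $M_j$. The formulas defining $c$ also define semilinear automorphisms of the stacks $\ms X_N$, compatible with the maps from $\Spec A_N$ and with change of $N$. They transform a cover $\ms Y$ into a cover ${}^c\ms Y$ and give bijections
$$
\ms Y(\Omega)\to{}^c\ms Y(\Omega),\qquad\ms Y(\Omega_j)\to{}^c\ms Y(\Omega_{j'}).
$$
The first carries the action of $\delta\in\Delta$ to that of $c\delta c^{-1}$, and the second carries the action of $\gamma\in\Pi_j$ to that of $c\gamma c^{-1}$. Under (\ref{fibers}), both are identified with the bijection $\ms Y(A_N)\to{}^c\ms Y(A_N)$, because the ring homomorphisms defining (\ref{fibers}) commute with $c$. This proves the formula.
\end{proof}

\end{document}
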